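\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{convention}{Convention}

\title{Groups with decidable conjugacy problem embed in finitely presented simple groups with decidable conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every countable group $H$ with decidable word problem embeds in a finitely presented simple group $G$ whose conjugacy classes are those of $H$ together with an explicit list of new ones. The conjugacy problems of $H$ and $G$ are Turing equivalent, and $G$ is torsion-free if $H$ is. This gives a Boone--Higman theorem for the conjugacy problem.
\end{abstract}

\section{Introduction}

We construct embeddings into finitely presented simple groups that preserve the conjugacy problem. In particular, we give a positive answer to the following question.
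\begin{quote}
Question 1. Does every group with decidable conjugacy problem embed in a finitely presented simple group with decidable conjugacy problem?
\end{quote}
We do not know a printed source for the question in this form. It joins two problems from the 1970's: the conjecture of Boone and Higman on simple overgroups \cite{BH}, and Collins' request for a version of Higman's embedding theorem that respects conjugacy \cite[Problem 5.22]{Kou}.

Let $H$ be a group with a finite or enumerated generating set. Its \emph{word problem} asks whether a given word is trivial. Its \emph{conjugacy problem} asks whether two given words are conjugate, and its \emph{power problem} asks whether one of two given words is a power of the other. A subgroup $H\le G$ is called a \emph{Frattini subgroup} if any two elements of $H$ that are conjugate in $G$ are conjugate in $H$.

Olshanskii and Sapir \cite{OS1} solved Collins' problem. They proved that a finitely generated group has decidable conjugacy problem if and only if it is a Frattini subgroup of a finitely presented group with decidable conjugacy problem. In \cite{OS2} they embedded every countable group with decidable power problem in a finitely presented group with decidable conjugacy problem. Darbinyan \cite{Dar} showed that a decidable word problem is not enough for this, even for torsion-free groups. The overgroups in \cite{OS1,OS2} are not simple.

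The Boone--Higman conjecture says that every finitely generated group with decidable word problem embeds in a finitely presented simple group; see \cite{BBMZ} for its history. It was recently proved in \cite{OA1}, and with overgroups of type $F_\infty$ in \cite{OA2}. Those overgroups are twisted Brin--Thompson groups. They always have torsion, and nothing is asserted about their conjugacy problem. That problem can be undecidable in a finitely presented simple group \cite{Sco}, and it is undecidable in the Brin--Thompson groups $nV$ for $n\ge2$ \cite{Sal}. An analogue for conjugacy of the original theorem of Boone and Higman was studied by Sacerdote \cite{Sac}.

We answer Question 1 by determining all conjugacy classes of a suitable simple overgroup.

\begin{theorem}\label{main}
Let $H$ be a countable group with decidable word problem. There are a finitely presented simple group $G$, a computable embedding $H\le G$, and a computable sequence $\tau_0,\tau_1,\ldots\in G$ of elements of infinite order such that the following holds.
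\begin{enumerate}
\item[(1)] $H$ is a Frattini subgroup of $G$.
\item[(2)] No $\tau_n$ is conjugate into $H$, and every element of $G$ that is not conjugate into $H$ is conjugate to exactly one $\tau_n$.
\item[(3)] The conjugacy problems of $G$ and $H$ are Turing equivalent.
\item[(4)] If $H$ is torsion-free, then so is $G$.
\end{enumerate}
\end{theorem}

The theorem contains both the Boone--Higman conjecture and the result of \cite{OS1} quoted above, and its proof uses neither of them.

\begin{corollary}\label{c1}
A finitely generated group has decidable conjugacy problem if and only if it is a Frattini subgroup of a finitely presented simple group with decidable conjugacy problem.
\end{corollary}

\begin{corollary}\label{c2}
If a group embeds in a finitely generated group with decidable conjugacy problem, then it embeds in a finitely presented simple group with decidable conjugacy problem. This applies to every countable group with decidable power problem.
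\end{corollary}

\begin{corollary}\label{c3}
Every torsion-free countable group with decidable word problem embeds in a torsion-free finitely presented simple group. Some torsion-free finitely presented simple group embeds in no finitely generated group with decidable conjugacy problem.
\end{corollary}

\begin{corollary}\label{c4}
Every recursively enumerable Turing degree is the degree of the conjugacy problem of a finitely presented simple group.
\end{corollary}

The group $G$ is an amalgam $Q_1*_CQ_2$ of two finitely presented ascending HNN extensions over a free group of rank five. The key point is that the two embeddings of $C$ can be chosen so that any two hyperbolic elements of $G$ with the same translation length are conjugate. This forces $G$ to be simple, and it removes the need to solve the conjugacy problem for hyperbolic elements.

Several ideas are borrowed. From \cite{OA1,OA2} we take the strategy of encoding a structure inside itself by long words, so that its word problem reduces to shorter instances of itself. The use of Kleene's recursion theorem and of an ascending HNN extension in this context also comes from there. We apply the strategy directly to groups, where those papers use monoids and rings. Lemma \ref{rope} combines Higman's rope trick \cite{Hig} with Mihailova's subgroup \cite{Mih}. Controlling conjugacy by making many elements conjugate goes back to \cite{HNN}; see also \cite{OS2,Osi}. Earlier simple amalgams are due to Camm \cite{Cam} and to Burger and Mozes \cite{BM}. Apart from normal forms for amalgams and HNN extensions \cite{LS} and the recursion theorem, the proof of Theorem \ref{main} relies on one cited result, Theorem \ref{bors} below.

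\section{Controlled extensions of countable groups}

\begin{convention}
Every group comes with a finite or enumerated generating set. Each generator has a computable positive integer \emph{weight}, equal to $1$ unless stated otherwise. The weight $\|g\|$ of a word is the sum of the weights of its letters. We call a group \emph{plain} if it is torsion-free and has decidable power problem, and hence decidable word problem.
\end{convention}

\begin{definition}
Let $Y\le\Gamma$, with the generators of $Y$ among those of $\Gamma$, and let $\lambda\ge1$. We say that $\Gamma$ is \emph{$\lambda$-controlled over} $Y$ if the following holds.
\begin{enumerate}
\item[(C1)] $Y$ is a Frattini subgroup of $\Gamma$. If $g\in\Gamma$ is not conjugate into $Y$, then neither is $g^m$ for any $m\ne0$.
\item[(C2)] An algorithm with an oracle for the word problem of $Y$ decides whether a word $g$ represents an element of $Y$. If so, it returns a word in the generators of $Y$ equal to $g$. All queries and the output have weight at most $\lambda\|g\|$.
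\item[(C3)] An algorithm with the same oracle decides whether $g$ is conjugate into $Y$. If so, it returns a word in the generators of $Y$ that is conjugate to $g$ and has weight at most $\lambda\|g\|$. If not, it goes on to decide membership in $\langle g\rangle$.
\end{enumerate}
\end{definition}

In (C3) a conjugator can be found by search. All the algorithms constructed below depend on $Y$ only through the oracle, and they depend computably on the remaining data.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $Y'$ is $\lambda$-controlled over $Y$ and $\Gamma$ is $\mu$-controlled over $Y'$, then $\Gamma$ is $\lambda\mu$-controlled over $Y$.
\item[(b)] If $M$ is plain, then $Y*M$ and $Y\times M$ are $1$-controlled over $Y$.
\item[(c)] A group controlled over a plain group is plain.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Compose the algorithms, answering queries about $Y'$ by (C2). Since $Y'$ is Frattini, an element of $Y'$ is conjugate into $Y$ in $\Gamma$ if and only if it is so in $Y'$. This gives (C1) and (C3).

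(b) Use the usual normal forms and cyclically reduced forms. If $g$ lies in $Y$, or is conjugate into $Y$, the required word is obtained by deleting the letters of $M$.

(c) Torsion-freeness follows from (C1), and the power problem is solved by (C2) and (C3).
\end{proof}

\begin{lemma}\label{hnn}
Let $M$ be plain, let $L\le M$ have decidable membership, and let $P$ be $Y*M$ or $Y\times M$. Let $\theta:L\to P$ be a homomorphism whose composition with the projection $P\to M$ is the identity. Suppose that from a word $l$ in the generators of $M$ that represents an element of $L$ one can compute a word for $\theta(l)$ whose $Y$-letters have total weight at most $\kappa\|l\|$. Then
\[
\Gamma=\langle P,s\mid s^{-1}ls=\theta(l),\ l\in L\rangle
\]
is $(1+2\kappa)$-controlled over $Y$. Moreover, with the oracle one can compute a Britton-reduced form of a word $g$ in which the $Y$-letters of each syllable have total weight at most $(1+\kappa)\|g\|$.
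\end{lemma}
\begin{proof}
We perform Britton reductions on $g$. At each moment, a syllable $p\in P$ stems from a subword of $g$. Let $\bar p$ be the word formed by the $M$-letters of that subword. It represents the projection of $p$ to $M$. Thus $p\in L$ if and only if $\bar p\in L$ and $p=\bar p$. Likewise $p\in\theta(L)$ if and only if $\bar p\in L$ and $p=\theta(\bar p)$.

We replace a pinch $s^{-1}ps$ by the word $\theta(\bar p)$, and a pinch $sps^{-1}$ by $\bar p$. Either replacement discards all $Y$-letters of $p$. So the $Y$-letters of a syllable are either letters of $g$ or come from words $\theta(\bar p)$ belonging to pairwise disjoint subwords of $g$. Their total weight is at most $(1+\kappa)\|g\|$, and the tests for pinches need only queries of weight at most $(1+2\kappa)\|g\|$. With Lemma \ref{basic}(b), this proves (C2) and the last assertion.

The projection to $M$ kills $Y$ and is injective on $L$ and on $\theta(L)$. Hence a nontrivial element of $Y$ fixes exactly one vertex of the Bass--Serre tree, namely the one with stabilizer $P$. It follows that an element conjugating it into $P$ lies in $P$, and that its roots lie in $P$. Elements of finite order are conjugate into $P$. So (C1) follows from Lemma \ref{basic}(b).

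For (C3), carry out the same reductions on the cyclic word $g$; the same bounds hold. If no letter $s$ remains, use Lemma \ref{basic}(b). Otherwise $g$ is hyperbolic, and an equality $w=g^m$ implies that $|m|$ is at most the number of letters $s^{\pm1}$ in $w$.
\end{proof}

We use Lemma \ref{hnn} in two ways. The first encodes a sequence of elements by three letters. Let $\mathbf w=(w_i)_{i\ge1}$ be a computable sequence of words in the generators of $Y$ with $\|w_i\|\le2i$. Put
\[
u_i=a^{-i}b^ia^i,\qquad
T(Y,\mathbf w)=\langle Y*F(a,b),\,s\mid s^{-1}u_is=u_iw_i,\ i\ge1\rangle .
\]
The freely reduced form of a reduced product $u_{i_1}^{\pm1}\cdots u_{i_k}^{\pm1}$ has exactly $i_1+\dots+i_k$ letters $b^{\pm1}$. So the $u_i$ freely generate a subgroup with decidable membership, and Lemma \ref{hnn} applies with $\kappa=2$. Thus $T(Y,\mathbf w)$ is $5$-controlled over $Y$. In it, the word
\[
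W_i=W_i(a,b,s)=u_i^{-1}s^{-1}u_is
\]
represents $w_i$.

Take a Britton-reduced form of an element, and write each of its syllables in the normal form of $Y*F(a,b)$. We call the factors from $Y$ that appear its \emph{$Y$-syllables}.

\begin{lemma}\label{sub}
Let $S\le Y$ contain all $w_i$, and let $\widehat S=\langle S,a,b,s\rangle\le T(Y,\mathbf w)$.
\begin{enumerate}
\item[(a)] An element lies in $\widehat S$ if and only if all its $Y$-syllables lie in $S$, whichever reduced form is used. In particular, $\widehat S\cap Y=S$.
\item[(b)] An element of $\widehat S$ that is conjugate into $Y$ is conjugate in $\widehat S$ into $S$.
\item[(c)] If $S=S_0*F$, where $F$ is freely generated by the $w_i$, then $\widehat S=S_0*F(a,b,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both associated subgroups lie in $S*F(a,b)$. So $\widehat S$ is the HNN extension of $S*F(a,b)$ with the same associated subgroups, and its reduced and cyclically reduced forms remain so in $T(Y,\mathbf w)$. Two reduced forms of one element differ by multiplying syllables by elements of the associated subgroups. This gives (a).

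In (b), cyclic reduction brings the element into $S*F(a,b)$. As in the proof of Lemma \ref{hnn}, it is then conjugate into $Y$ within $Y*F(a,b)$. Hence its cyclically reduced form in $S*F(a,b)$ lies in $S$.

For (c), use the $i$th HNN relation to eliminate the generator $w_i$, for every $i$.
\end{proof}

The second use of Lemma \ref{hnn} produces finite presentations. We need the following consequence of \cite[Theorem 1.1]{BORS}, where the overgroup is given a recursive isoperimetric function.

\begin{theorem}[\cite{BORS}]\label{bors}
Every finitely generated group $Z$ with decidable word problem is a subgroup of a finitely presented group $\Pi$ with decidable word problem such that, for some constant $\kappa$, the word lengths satisfy $|z|_Z\le\kappa|z|_\Pi$ for all $z\in Z$.
\end{theorem}

\begin{lemma}\label{rope}
Let $Z=\langle\alpha,\beta,\gamma\rangle$ have decidable word problem. There are a finite presentation $\langle X\mid R\rangle$ with $\alpha,\beta,\gamma\in X$ and an integer $\mu$ with the following property. For every set $J$ of words in $\alpha,\beta,\gamma$, the group $\langle X\mid R\cup J\rangle$ contains $A=Z/\langle\!\langle J\rangle\!\rangle$ and is $\mu$-controlled over it.
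\end{lemma}

Here $A$ may carry further weighted generators, which are then also counted as generators of the larger group.

\begin{proof}
Take $\Pi$ from Theorem \ref{bors}. Let $F$ be free on a finite generating set of $\Pi$ that contains $\alpha,\beta,\gamma$, and write $f\mapsto\bar f$ for the map $F\to\Pi$. The subgroup
\[
\Delta=\{(f_1,f_2)\in F\times F:\bar f_1=\bar f_2\}
\]
has decidable membership. It is generated by the pairs $(x,x)$ and $(r,1)$, where $x$ and $r$ run over the generators and the defining relators of $\Pi$. So the double
\[
M=(F\times F)*_\Delta(F\times F)'
\]
is finitely presented and torsion-free, and cyclically reduced forms in it are computable. It is plain, since a nontrivial element is either hyperbolic or conjugate into a copy of $F\times F$.

Let $V=F(\alpha,\beta,\gamma)\times1$, let $V'$ be its copy in the second factor, and put $L=\langle V,V'\rangle$. We show that membership in $L$ is decidable. The groups $V$ and $V'$ meet $\Delta$ in the same subgroup, so reduced products of their elements are reduced in $M$. Therefore $L\cap\Delta=V\cap\Delta$, and the first syllable of an element of $L\setminus\Delta$ lies in $V\Delta$ or in $V'\Delta$. Now $(f_1,f_2)\in V\Delta$ if and only if $\bar f_1\bar f_2^{-1}\in Z$, which is decidable by Theorem \ref{bors}. If the first syllable of $m$ lies in $v\Delta$ with $v\in V\cup V'$, we replace $m$ by $v^{-1}m$, which has fewer syllables. Repeating this decides whether $m\in L$.

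The rules $(f_1,f_2)\mapsto\bar f_1$ and $(f_1,f_2)'\mapsto\bar f_2$ agree on $\Delta$, so they define a homomorphism $\pi:M\to\Pi$. It maps $V$ onto $Z$, kills $V'$, and does not increase word length. For $l\in L$ we can therefore compute a word in $\alpha,\beta,\gamma$ for $\pi(l)$ of length at most $\kappa\|l\|$. By Lemma \ref{hnn}, the group
\[
\Gamma=\langle A\times M,\ \rho\mid\rho^{-1}l\rho=\pi(l)\,l,\ l\in L\rangle
\]
is $\mu$-controlled over $A$, with $\mu$ independent of $J$.

Let $X$ consist of $\alpha,\beta,\gamma,\rho$ and the generators of $M$. Let $R$ consist of the defining relations of $M$, the relations saying that $\alpha,\beta,\gamma$ commute with the generators of $M$, and the relations
\[
\rho^{-1}(x,1)\rho=x\cdot(x,1),\qquad\rho^{-1}(x,1)'\rho=(x,1)'\qquad(x\in\{\alpha,\beta,\gamma\}).
\]
If $r$ is any relator of $Z$, then $(r,1)=(r,1)'$ in $M$. Conjugating by $\rho$ gives $r\cdot(r,1)=(r,1)'$, so $r=1$ follows from $R$. Hence $\Gamma=\langle X\mid R\cup J\rangle$.
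\end{proof}

\section{The construction of the vertex groups}

We first build a group $Q$ for every computer program. The program that we actually need will be chosen in Section \ref{edge}.

Let $y_1,y_2,\ldots$ be letters with $\|y_j\|=j$. Enumerate all programs that print a finite or infinite sequence of pairs of words in these letters. We give each printed pair a \emph{position}. This is the least positive integer that exceeds the position of the preceding pair, the weights of both words, and the running time up to the moment of printing. A position $i$ that receives no pair is called \emph{vacant} and is assigned the pair $(y_{2i},y_{2i})$.

Write $(w^1_{e,i},w^2_{e,i})$ for the pair in position $i$ for program $e$. This pair is computable from $e$ and $i$, its words have weight at most $2i$, and vacancy is decidable.

Fix a group $H$ with decidable word problem and a \emph{side} $\nu\in\{1,2\}$. Put $\mathbf w_e=(w^\nu_{e,i})_{i\ge1}$ and
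\[
Z_e=T(F(y_1,y_2,\ldots),\mathbf w_e),\qquad Z^\flat=H*Z_1*Z_2*\cdots,
\]
where each $Z_e$ has its own copy of the letters. By Lemma \ref{basic}(c), the groups $Z_e$ are plain, uniformly in $e$.

Choose a computable sequence $\mathbf g=(g_n)$ that lists the generators of $Z^\flat$, padded with empty words so that $\|g_n\|\le n$. Define $Z=T(Z^\flat,\mathbf g)$, using letters $\alpha,\beta,\gamma$ in place of $a,b,s$. Then $Z$ has decidable word problem. It is generated by $\alpha,\beta,\gamma$, because $g_n=W_n(\alpha,\beta,\gamma)$. Lemma \ref{rope} provides $X=\{x_1,\ldots,x_r\}$, $R$ and $\mu$. Put $\lambda=25\mu$. None of these data depends on a particular program.

Now fix $e$. From here on, $y_j,a,b,s$ denote the letters of the factor $Z_e$, and $w_i=w^\nu_{e,i}$. We call $y_{2\lambda+2j-1}$, for $1\le j\le r$, the \emph{copy letters}, and we let $\mathcal Y$ be the set of all other letters $y_j$. Copy letters have weight greater than $2\lambda$, so
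\begin{equation}\label{half}
\text{a word of weight at most $\lambda n$ contains at most $n/2$ copy letters.}
\end{equation}
Let $\sigma$ be the substitution that sends $x_j$ to a computably chosen word in $\alpha,\beta,\gamma$ representing $y_{2\lambda+2j-1}$ in $Z$. Define
\[
E=\langle X\mid\sigma^n(R),\ n\ge0\rangle,\qquad
Q=\langle X,\varphi\mid R,\ \varphi^{-1}x\varphi=\sigma(x)\ (x\in X)\rangle .
\]
The group $Q$ is finitely presented. Let $\chi:Q\to\mathbb Z$ be the exponent sum of $\varphi$.

\begin{lemma}\label{chain}
The substitution $\sigma$ induces an injective endomorphism of $E$, and $Q$ is the corresponding ascending HNN extension. There is a chain of subgroups
\[
B=H*\sigma(E)\ \le\ Y=B*F(\mathcal Y)\ \le\ T=T(Y,\mathbf w_e)\ \le\ E,
\]
where $\sigma(E)$ is generated by the copy letters. The group $E$ is $\lambda$-controlled over each of $B$, $Y$ and $T$. If a word of length $n$ in $X$ represents an element of $T$, then its $Y$-syllables can be computed, with the oracle, as words of weight at most $\lambda n$. Finally, $\alpha^m\notin T$ for $m\ne0$.
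\end{lemma}
\begin{proof}
Let $E'$ be an abstract copy of $E$ on the copy letters. Define $B$, $Y$ and $T$ with $E'$ in place of $\sigma(E)$. The set $J=\bigcup_{n\ge1}\sigma^n(R)$ consists of the defining relators of $E'$, rewritten in $\alpha,\beta,\gamma$. Comparing presentations, we get
\[
A=Z/\langle\!\langle J\rangle\!\rangle=T(T*O,\mathbf g),
\]
where $O$ is the free product of the groups $Z_{e'}$ with $e'\ne e$. The group $O$ is plain. Since $\langle X\mid R\cup J\rangle=E$, Lemma \ref{rope} gives a chain
\[
B\le Y\le T\le T*O\le A\le E
\]
whose steps are controlled with constants $1,5,1,5,\mu$. The map induced by $\sigma$ is the isomorphism $E\to E'$ followed by the inclusion, so it is injective.

A word of length $n$ lying in $T$ can be rewritten in the generators of $T$ with weight at most $5\mu n$. By Lemma \ref{hnn}, its $Y$-syllables then have weight at most $15\mu n\le\lambda n$. The last assertion holds because $(T*O)*F(\alpha,\beta)$ embeds in $A$.
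\end{proof}

Call an element of $Q$ \emph{regular} if it is not conjugate in $Q$ into $H$. In particular, regular elements are nontrivial, and all elements with $\chi\ne0$ are regular.

\begin{lemma}\label{Q}
The following holds, and the algorithms are uniform in $e$.
\begin{enumerate}
\item[(a)] The word problem of $E$ and membership in $\sigma(E)$ are decidable.
\item[(b)] $H$ is a Frattini subgroup of $Q$.
\item[(c)] An element of $E$ that is not conjugate in $E$ into $B$ is regular. Nonzero powers of regular elements are regular.
\item[(d)] One can decide whether $g\in E$ is regular and, if it is, decide membership in $\langle g\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (C2), the word problem for a word of length $n\ge1$ in $X$ reduces to the word problem of $B$ for words of weight at most $\lambda n$. By \eqref{half}, that reduces to the word problem of $H$ and to the word problem of $E$ for words of length at most $n/2$. So this recursive procedure terminates, and it is correct by induction on $n$. All the oracles in Lemma \ref{chain} are now computable, and (a) follows.

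Call $g\in E$ \emph{terminal} if it is conjugate in $E$ into neither $H$ nor $\sigma(E)$. Such an element is either not conjugate into $B$, or conjugate to a hyperbolic element of the free product $B$. By (C1)--(C3), its nonzero powers are terminal and membership in $\langle g\rangle$ is decidable.

Let $g$ be a word of length $n$. Using (C3), cyclic reduction in $B$ and \eqref{half}, we can find one of three things: that $g$ is conjugate into $H$, that $g$ is terminal, or that $g$ is conjugate to $\sigma(g')$ for a word $g'$ of length at most $n/2$. In the third case we repeat the step with $g'$. In this way we compute $m\ge0$ and $g^*\in E$ such that
\begin{equation}\label{descent}
\text{$g$ is conjugate in $E$ to $\sigma^m(g^*)$, and $g^*$ lies in $H$ or is terminal.}
\end{equation}

Two elements $g,g'\in E$ are conjugate in $Q$ if and only if $\sigma^m(g)$ and $\sigma^n(g')$ are conjugate in $E$ for some $m,n\ge0$. The subgroup $\sigma(E)$ is Frattini in $E$, so we may take $\min(m,n)=0$. Consequently, if neither element is conjugate in $E$ into $\sigma(E)$, then conjugacy in $Q$ implies conjugacy in $E$.

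This applies to terminal elements and to nontrivial elements of $H$. Since $H$ is Frattini in $E$, we get (b). We also get that terminal elements are regular. So in \eqref{descent}, $g$ is regular exactly when $g^*$ is terminal. Every element of $\ker\chi$ is conjugate into $E$, so this proves (c) and the first part of (d). Membership in $\langle g\rangle$ reduces to membership in $\sigma^m(E)$ and in $\langle g^*\rangle$.
\end{proof}

In $Q$, put
\[
\psi=\sigma(y_1),\qquad C=\langle\varphi,\psi,a,b,s\rangle=\langle\varphi,y_1,a,b,s\rangle .
\]
The element $\psi$ is regular by Lemma \ref{Q}(c), since $y_1$ is not conjugate into $B$. Define an increasing sequence of subgroups of $C\cap T$ by
\[
D_0=1,\qquad D_{d+1}=\langle\sigma(D_d),y_1,a,b,s\rangle,
\]
and let $D$ be their union. Note that every $w_i=W_i(a,b,s)$ lies in $D_1$.

\section{The construction of the edge group}\label{edge}

Apply the preceding section on side $1$ to the group $H$ of Theorem \ref{main}, and on side $2$ to the trivial group. For each $e$ we get groups $Q_1$ and $Q_2$. We add a subscript to indicate the side when necessary.

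We now describe a procedure that is given $e$ and prints pairs of words. A \emph{spare letter} is a letter $y_j\in\mathcal Y$ with $j>1$ odd. On each side, a spare letter $z$ will be used in at most one of the following ways, and only once:
\begin{enumerate}
\item[(I)] in one word $z^{-1}p$, with $p\in\sigma(E)$;
\item[(II)] in one word $z^{-1}gz$, with $g\in\sigma(E)$ regular;
\item[(III)] in two words $vz$ and $zq$, with $v,q\in\sigma(E)$.
\end{enumerate}
Elements of $\sigma(E)$ are printed as words in the copy letters.

A \emph{block} is one of the following: $y_1^{\pm1}$; the letter $y_{2i}^{\pm1}$ for a vacant position $i$ of program $e$; a printed word of type I or III, or its inverse; or a nonzero power $z^{-1}g^nz$ of a printed word of type II.

In type III we shall need $v,q\notin C$. But $C$ depends on words that have not been printed yet. The next algorithm deals with this difficulty.

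\medskip\noindent\textbf{The test.}
Fix a side and a word $h_0$ in $X$, and suppose that finitely many words have been printed. Let $K$ bound the lengths of the words in $X$ whose images under $\sigma$ are the elements $p,v,q$ printed so far. Put $\ell=\max(|h_0|,4K)$. A block is \emph{available} unless it comes from a word that has not been printed yet.

For every word $h$ in $X$ of length at most $\ell$, decide whether $h\in T$. If so, compute its $Y$-syllables as in Lemma \ref{chain}. Write each of them in the normal form of $Y=B*F(\mathcal Y)$:
\begin{equation}\label{nf}
k_0z_1^{\varepsilon_1}k_1\cdots z_m^{\varepsilon_m}k_m,\qquad k_t\in B,\ z_t\in\mathcal Y,\ \varepsilon_t=\pm1.
\end{equation}
The letters $z_t$ that occur here are said to be \emph{seen}. A \emph{reading} of this syllable is an expression of it as a product
\begin{equation}\label{read}
\sigma(c_0)\,\xi_1\,\sigma(c_1)\cdots\xi_n\,\sigma(c_n),\qquad c_t\in E,
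\end{equation}
where the $\xi_t$ are available blocks whose $\mathcal Y$-letters, taken in order, are $z_1^{\varepsilon_1},\ldots,z_m^{\varepsilon_m}$.

There are finitely many readings, and they can be computed. Indeed, each letter occurs in at most two printed words. A block of type II is determined by one $k_t$, which has to be a nonzero power of $g$; this is decidable by Lemma \ref{Q}(d). Once the blocks are chosen, each $\sigma(c_t)$ equals one of the syllables $k_j$, multiplied on either side by at most one of $p^{\pm1},v^{\pm1},q^{\pm1}$. That syllable must lie in $\sigma(E)$. By \eqref{half}, $c_t$ is then given by a word of length at most $\ell/2+2K\le\ell$.

The \emph{accepted} words form the smallest set of words of length at most $\ell$ with two properties. It contains the words that are trivial in $E$. It also contains a word $h\in T$ whenever every $Y$-syllable of $h$ has a reading in which all the words $c_t$ are accepted. This finite set is computable. The test \emph{rejects} $h_0$ if $h_0$ is not accepted.

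\medskip\noindent\textbf{The procedure.}
Go through a computable list of all tasks of the three kinds below. Whenever letters are needed, choose distinct spare letters on the relevant side that have been neither used nor seen so far. Put $\nu(t)=1$ for odd $t$ and $\nu(t)=2$ for even $t$.
\begin{enumerate}
\item[(A)] The data are a side $\nu$ and $g\in\sigma(E_\nu)$. If $g$ is regular, print the pair that has $z^{-1}gz$ on side $\nu$ and $z'^{-1}\psi z'$ on the other side.
\item[(B)] The data are a side $\nu$, an element $k\in\sigma(E_\nu)$ and $j\ge1$. Print the pair that has $z^{-1}k\,\sigma^j(z)$ on side $\nu$ and $z'^{-1}$ on the other side. Both words are of type I.
\item[(C)] The data are $n\ge1$ and elements $q_t,v_t\in\sigma(E_{\nu(t)})$ for $t\in\mathbb Z/2n\mathbb Z$. Run the test on all $\sigma^{-1}(q_t)$ and $\sigma^{-1}(v_t)$. If all are rejected, choose letters $z_t$ and print $2n$ pairs. The $t$th pair has $z_tq_t$ on side $\nu(t)$ and $v_{t+1}z_{t+1}$ on side $\nu(t+1)$.
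\end{enumerate}
By Lemma \ref{Q}, every task is completed in finite time, whatever $e$ is, and the procedure depends computably on $e$. By Kleene's recursion theorem, there is an $e$ such that program $e$ prints the same sequence as the procedure does when it is given $e$. \emph{We fix this $e$ from now on.} The printed words are then exactly the words $w_i$ in the non-vacant positions.

\begin{lemma}\label{C}
On each side, the following holds.
\begin{enumerate}
\item[(a)] $C$ is freely generated by $\varphi,\psi,a,b,s$.
\item[(b)] $C\cap E=D$, and every run of the test rejects its input $h_0$ if and only if $h_0\notin C$.
\item[(c)] Every nontrivial element of $C$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
All blocks lie in $D$, and $\sigma(D)\le D$. So every accepted word represents an element of $D$. We prove the following three statements together, by induction on $d$.
\begin{enumerate}
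\item[$(1_d)$] $D_d$ is freely generated by $\sigma^k(y_1),\sigma^k(a),\sigma^k(b),\sigma^k(s)$ for $0\le k<d$.
\item[$(2_d)$] In every run of the test, every word of length at most $\ell$ that represents an element of $D_d$ is accepted.
\item[$(3_d)$] Every nontrivial element of $D_d$ is regular.
\end{enumerate}
They are clear for $d=0$. Assume them for $d$. By $(2_d)$, all the elements $v,q$ that ever occur in words of type III lie outside $\sigma(D_d)$. Put
\[
S=\langle\sigma(D_d),y_1,w_1,w_2,\ldots\rangle\le Y,
\]
so that $D_{d+1}=\widehat S$ in the notation of Lemma \ref{sub}.

Every element of $S$ is a product \eqref{read} with $c_t\in D_d$ and with arbitrary blocks. We may assume that the product is \emph{reduced}: if $c_t=1$ with $0<t<n$, then $\xi_t$ and $\xi_{t+1}$ are neither mutually inverse nor powers of the same word of type II.

We claim that no $\mathcal Y$-letter cancels in a reduced product. Suppose that $z^{\varepsilon}$ and $z^{-\varepsilon}$ are consecutive $\mathcal Y$-letters, and let $k\in\sigma(E)$ be the element between them. There are three cases.
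\begin{itemize}
\item Both letters lie in one block. Then $k=g^m$ with $g$ regular and $m\ne0$, so $k\ne1$.
\item They lie in consecutive blocks $\xi_t,\xi_{t+1}$ that come from the same word. Then $k$ is conjugate to $\sigma(c_t)$, which is nontrivial since the product is reduced.
\item They lie in consecutive blocks that come from the two words $vz$ and $zq$. Then $k$ is one of $cq^{-1}$, $qc$, $v^{-1}c$, $cv$, where $c=\sigma(c_t)$. It is nontrivial since $v,q\notin\sigma(D_d)$.
\end{itemize}
This proves the claim. Hence
\[
S=\sigma(D_d)*\langle y_1\rangle*F(w_1,w_2,\ldots),\qquad S\cap\sigma(E)=\sigma(D_d).
\]
Lemma \ref{sub}(c) now gives $(1_{d+1})$, and Lemma \ref{sub}(a) gives
\begin{equation}\label{meet}
D_{d+1}\cap\sigma(E)=\sigma(D_d).
\end{equation}

To prove $(2_{d+1})$, consider a run of the test and a word $h\in D_{d+1}$ of length at most $\ell$. By Lemma \ref{sub}(a), each $Y$-syllable of $h$ lies in $S$, so it is a reduced product. By the claim, the $\mathcal Y$-letters of its blocks occur in the normal form \eqref{nf}, and so they are seen in this run. No word printed later uses a seen letter. Thus all these blocks are available, and the product is a reading. Its words $c_t$ are accepted by $(2_d)$. So $h$ is accepted.

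To prove $(3_{d+1})$, suppose that $c\in D_{d+1}$ is nontrivial and not regular. By Lemma \ref{Q}(c), it is conjugate in $E$ into $B$. Since $T$ is Frattini in $E$, Lemma \ref{sub}(b) allows us to assume that $c\in S$. Since $Y$ is Frattini in $E$, the element $c$ is conjugate in $Y$ into $B$. So the normal forms of its powers have boundedly many $\mathcal Y$-letters.

By the claim, the reduced products for the powers of $c$ then have boundedly many blocks. In view of the free decomposition of $S$, this means that $c$ is conjugate in $S$ either into $\sigma(D_d)$ or to a power of a word of type II. It is regular in the first case by $(3_d)$, and in the second by Lemma \ref{Q}(c). This contradiction completes the induction.

Take a nontrivial reduced word in $\varphi,y_1,a,b,s$. If its exponent sum in $\varphi$ is nonzero, then it is regular. Otherwise its conjugate by a suitable power of $\varphi$ is a nontrivial reduced word in the generators listed in some $(1_d)$. It is then nontrivial, and regular by $(3_d)$. This proves (a) and (c).

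It also shows that for every $g\in C\cap E$ we have $\sigma^m(g)\in D$ for some $m\ge0$. By \eqref{meet}, $D\cap\sigma(E)=\sigma(D)$, and so $g\in D$. Thus $C\cap E=D$, and the rest of (b) follows from the statements $(2_d)$.
\end{proof}

\section{The amalgam and its conjugacy classes}

By Lemma \ref{C}(a), we can form
\[
G=Q_1*_CQ_2
\]
by identifying the letters $a,b,s$ of the two sides, and identifying $\varphi$ on each side with $\psi$ on the other. The group $G$ is finitely presented.

Write $\varphi_\nu$ for the stable letter of $Q_\nu$. Then $\varphi_{3-\nu}\in\sigma(E_\nu)$, and so $\chi_\nu(\varphi_{3-\nu})=0$. The two words of a pair printed in position $i$ are equal in $G$, since both represent $W_i(a,b,s)\in C$. Also, $C$ has infinite index in both factors, because $C\cap E=D\le T$ contains no nonzero power of $\alpha$.

\begin{lemma}\label{ell}
Every regular element of $Q_1$ or $Q_2$ is conjugate in $G$ to $\varphi_1$.
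\end{lemma}
\begin{proof}
Let $g\in Q_\nu$ be regular. If $\chi_\nu(g)=0$, we may conjugate $g$ into $\sigma(E_\nu)$. Task (A) then gives $z^{-1}gz=z'^{-1}\varphi_\nu z'$ in $G$, so $g$ is conjugate to $\varphi_\nu$. This applies to $\varphi_2\in Q_1$, so $\varphi_2$ is conjugate to $\varphi_1$.

If $\chi_\nu(g)\ne0$, then $g$ or $g^{-1}$ is conjugate to $k\varphi_\nu^{-j}$ with $k\in\sigma(E_\nu)$ and $j\ge1$. Task (B) gives a letter $z$ and a position $i$ with
\[
z^{-1}k\varphi_\nu^{-j}z=z^{-1}k\,\sigma^j(z)\,\varphi_\nu^{-j}=W_i\,\varphi_\nu^{-j}.
\]
So $g$ is conjugate to a nontrivial element $c\in C$ with $\chi_{3-\nu}(c)=0$. By Lemma \ref{C}(c), $c$ is regular in $Q_{3-\nu}$, and the first case applies to it.
\end{proof}

\begin{lemma}\label{hyp}
Any two hyperbolic elements of $G$ that have the same translation length on the Bass--Serre tree are conjugate.
\end{lemma}
\begin{proof}
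After conjugation, the two elements are $q_1\cdots q_{2n}$ and $v_1\cdots v_{2n}$, with $q_t,v_t\in Q_{\nu(t)}\setminus C$. We can move a power of $\varphi_{\nu(t)}$ from the end of $q_t$ to the beginning of $q_{t+1}$, reading indices cyclically. This changes neither the conjugacy class nor $\chi_{\nu(t+1)}(q_{t+1})$. So we may assume that $\chi_{\nu(t)}(q_t)=0$ for all $t$, and the same for the $v_t$.

The subgroups $E_{\nu,m}=\varphi_\nu^mE_\nu\varphi_\nu^{-m}$ increase with $m$ and exhaust $\ker\chi_\nu$. For $m\ge-1$ they contain $\varphi_{3-\nu}$. Choose $m\ge0$ such that $q_t,v_t\in E_{\nu(t),m}$ for all $t$, and replace every factor $x$ by $f^{-1}xf$, where $f=\varphi_1^{m+1}\varphi_2^{m+1}\in C$. The factors now lie in $E_{\nu(t),-1}=\sigma(E_{\nu(t)})$, and they still lie outside $C$.

By Lemma \ref{C}(b), all the tests in the corresponding task (C) reject, so its $2n$ pairs are printed. Let $c_t\in C$ be the element represented by the $t$th pair. In $Q_{\nu(t)}$ we have $c_{t-1}=v_tz_t$ and $c_t=z_tq_t$. Hence $c_{t-1}q_t=v_tc_t$. Since $c_0=c_{2n}$, it follows that
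\[
c_0\,q_1\cdots q_{2n}=v_1\cdots v_{2n}\,c_0.\qedhere
\]
\end{proof}

\begin{lemma}\label{simple}
The group $G$ is simple.
\end{lemma}
\begin{proof}
Let $N$ be a nontrivial normal subgroup. We first show that it contains a hyperbolic element. Suppose that $1\ne g\in N$ lies in $Q_\nu$. All nontrivial elements of $Q_2$ are regular. So if $g\in C$, Lemma \ref{ell} lets us replace $g$ by an element of $Q_2\setminus C$. We may thus assume that $g\in Q_\nu\setminus C$. For $x\in Q_{3-\nu}\setminus C$, the element $gx^{-1}gx\in N$ is hyperbolic.

By Lemma \ref{hyp}, $N$ contains all hyperbolic elements of some translation length $2n$. Let $q\in Q_\nu$, for either $\nu$. Choose a reduced alternating product $u$ of length $2n$ whose first factor lies in $Q_\nu\setminus(C\cup q^{-1}C)$. Both $u$ and $qu$ have translation length $2n$, so $q\in N$. Thus $N=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
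The group $G$ is finitely presented and simple. The embedding $H\le Q_1\le G$ is computable, since each generator of $H$ is a computable word in $\alpha,\beta,\gamma$.

By Lemma \ref{C}(c), a nontrivial element of $H$ is not conjugate in $Q_1$ into $C$. So it fixes just one vertex of the Bass--Serre tree of $G$, the one with stabilizer $Q_1$. An element of $G$ that conjugates it into $H$ therefore lies in $Q_1$, and (1) follows from Lemma \ref{Q}(b).

Choose $x\in Q_1\setminus C$ and $x'\in Q_2\setminus C$. Put $\tau_0=\varphi_1$ and $\tau_n=(xx')^n$ for $n\ge1$. These elements have infinite order. They are pairwise non-conjugate, because $\tau_n$ has translation length $2n$. None is conjugate into $H$, because $\tau_0$ fixes an edge and the others are hyperbolic. An elliptic element that is not conjugate into $H$ is conjugate to a regular element of $Q_1$ or $Q_2$, and so to $\tau_0$ by Lemma \ref{ell}. A hyperbolic element is conjugate to some $\tau_n$ by Lemma \ref{hyp}. This proves (2), and (4) follows from it.

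By (1), the conjugacy problem of $H$ reduces to that of $G$. Conversely, let two words in the generators of $G$ be given. Enumerate the consequences of the finite presentation until each word has been shown to be conjugate to a word in the generators of $H$ or to some $\tau_n$. This search ends by (2). If both words land in $H$, then by (1) it remains to ask whether they are conjugate there. Otherwise they are conjugate if and only if they land on the same $\tau_n$. This proves (3).
\end{proof}

Corollary \ref{c1} follows from parts (1) and (3) of Theorem \ref{main}. For Corollary \ref{c2}, apply the theorem to the overgroup; for a group with decidable power problem, such an overgroup is provided by \cite[Theorem 1]{OS2}. The first statement of Corollary \ref{c3} is part (4). The second follows by applying the first to the torsion-free group of \cite[Theorem 1]{Dar}, which has decidable word problem and embeds in no finitely generated group with decidable conjugacy problem. Finally, by \cite{Col}, every recursively enumerable degree is the degree of the conjugacy problem of a finitely presented group with decidable word problem. Part (3) then gives Corollary \ref{c4}.

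\end{document}
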